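\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathbb D}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\dbar}{\overline\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\subjclass[2020]{37F80 (primary), 37A25, 37D25, 42B20, 60F05 (secondary)}
\keywords{Complex H\'enon maps, Exponential mixing of all orders, Fourier decay}

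\begin{document}

\title{Every complex H\'enon map is exponentially mixing\\
uniformly in the frequency and has Fourier decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the measure of maximal entropy of every complex H\'enon map is
exponentially mixing of all orders for the observables $e^{iP}$, with constants
independent of the coefficients of the real polynomials $P$. Exponential mixing
and the Central Limit Theorem therefore hold on the Wiener algebra, with no
modulus of continuity. We also prove that the Fourier transform of this measure
decays polynomially.
\end{abstract}

\maketitle

\noindent{\bf Notation.}
We write $\langle\mu,g\rangle$ for $\int g\,d\mu$, and $\D(t,r)$ for a disc in
$\C$. The symbols $\lesssim$ and $\asymp$ hide multiplicative constants, and
$C,c$ are positive constants that may change from line to line. For a real
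function $\Psi$ on $\C^2$, $\partial\Psi$ is the $\C$-linear form such that
$d\Psi=2\Re\partial\Psi$. The norm $\|P\|$ of a polynomial is the largest modulus
of its coefficients.

\section{Introduction}

A complex H\'enon map $f$ has a unique measure of maximal entropy $\mu$, which is
hyperbolic and Bernoulli \cite{BLS93}. Dinh \cite{Dinh05} showed that $\mu$ is
exponentially mixing. Bianchi and Dinh \cite{BD} extended this to all orders: if
$n_0\le\dots\le n_\kappa$ and $n$ is the smallest of the gaps $n_{j+1}-n_j$, then
\begin{equation}\label{e:BD}
\Big|\Big\langle\mu,\prod_{j=0}^\kappa g_j\circ f^{n_j}\Big\rangle
-\prod_{j=0}^\kappa\langle\mu,g_j\rangle\Big|
\le C_\kappa\, d^{-n/2}\prod_{j=0}^\kappa\|g_j\|_{\Cc^2},
\end{equation}
where $d$ is the degree of $f$. They deduced the Central Limit Theorem (CLT) for
H\"older observables.

Like the usual estimates on the decay of correlations, \eqref{e:BD} loses
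derivatives. It says nothing about waves $e^{i\xi\cdot z}$ whose frequency exceeds
a certain exponential of $n$. Hyperbolicity alone cannot remove this loss: for a
linear Anosov map and every $n$, there are two non-trivial characters whose
correlation at time $n$ equals $1$. The purpose of this paper is to show that for
H\'enon maps there is no such loss.

\begin{theorem}\label{t:mixing}
Let $f$ be a complex H\'enon map and $\mu$ its measure of maximal entropy. For all
$\kappa,D\ge1$ there are $C>0$ and $0<\vartheta<1$ such that
\[
\Big|\Big\langle\mu,\prod_{j=0}^\kappa e^{iP_j\circ f^{n_j}}\Big\rangle
-\prod_{j=0}^\kappa\langle\mu,e^{iP_j}\rangle\Big|
\le C\,\vartheta^{\min_j(n_{j+1}-n_j)}
\]
for all integers $n_0\le\dots\le n_\kappa$ and all real polynomials
$P_0,\dots,P_\kappa$ on $\C^2\simeq\R^4$ of degree at most $D$.
\end{theorem}

The constants do not depend on the size of the coefficients. For instance, the
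fractional parts of $R_0\Re z_1$ at time $0$ and of $R_1\Re z_1$ at time $n$ are
independent up to an exponentially small error in each Fourier mode, whatever the
magnifications $R_0$ and $R_1$.

\begin{definition}
Let $E_D$ be the space of real functions $u=\int e^{iP}dm(P)$ on the support $J^*$
of $\mu$, where $m$ is a finite complex measure on the real polynomials of degree
at most $D$. The norm of $u$ is the infimum of the total variations of such $m$.
\end{definition}

The space $E_1$ is the real Wiener algebra of $J^*$. It contains the smooth
functions. Its elements share no modulus of continuity, since the waves
$e^{i\xi\cdot z}$ are not equicontinuous on $J^*$.

\begin{corollary}\label{c:wiener}
The estimate \eqref{e:BD} holds with the norm of $E_D$ in place of the $\Cc^2$
norm and $\vartheta^n$ in place of $d^{-n/2}$. Moreover, every $u\in E_D$ satisfies
the CLT with respect to $\mu$.
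\end{corollary}

Our second result concerns a single wave. We say that $f$ is \emph{real} if $J^*$
lies in a totally real affine plane. In that case we choose complex affine
coordinates in which this plane is $\R^2$, and we set $\K:=\R$. Otherwise we set
$\K:=\C$. We regard $V:=\K^2$ as a real vector space.

\begin{theorem}\label{t:fourier}
Let $f$ be a complex H\'enon map and $\mu$ its measure of maximal entropy. There
are $r\in\mathbb N$ and $\rho>0$ such that
\[
|\langle\mu,e^{iR\psi}\rangle|\lesssim R^{-\rho}+\mu\{|d\psi|\le R^{-\rho}\}
\]
for all $R\ge1$ and all $\psi:V\to\R$ with $\|\psi\|_{\Cc^r}\le1$. Moreover, for
every $D$ there is $\rho_D>0$ such that
$|\langle\mu,e^{iP}\rangle|\lesssim\|P-P(0)\|^{-\rho_D}$ for all real polynomials
$P$ on $V$ of degree at most $D$. In particular,
$|\widehat\mu(\xi)|\lesssim|\xi|^{-\rho_1}$ for $\xi\in V$.
\end{theorem}

Thus $J^*$ has positive Fourier dimension in $V$, and keeps it after any smooth
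change of coordinates. By the criterion of Davenport, Erd\H os and LeVeque
\cite{DEL}, if $P$ is non-constant on $V$ then $P(z)$ is normal in every base for
$\mu$-almost every $z$.

Polynomial Fourier decay was proved by Bourgain and Dyatlov \cite{BoDy} for limit
sets of convex co-compact Fuchsian groups, and by Leclerc for hyperbolic rational
maps \cite{Lec23} and for non-linear area-preserving Axiom A surface
diffeomorphisms \cite{Lec25}. The last paper is the closest to
Theorem~\ref{t:fourier}. Here we assume neither uniform hyperbolicity, nor
non-linearity, nor anything on the Jacobian. We know of no earlier result of the
type of Theorem~\ref{t:mixing}.

\medskip

The proof has three steps. We first show that $\mu$ is described by a Bernoulli
tower with exponential tails. By the work of Buzzi, Crovisier and Sarig \cite{BCS},
it suffices to prove that the Lyapunov exponents are continuous along measures
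whose entropy tends to $\log d$. This is known for real surfaces \cite{BCS22}, and
in higher dimension under an entropy gap \cite{BLT} that H\'enon maps do not have.
We obtain it from the subharmonicity of the Green function on unstable manifolds.
A different quantitative Pesin theory for H\'enon maps is developed in \cite{DDK}.

We then show that the unstable direction is a rough function along every stable
manifold of the tower: it is rarely close to a given smooth function. This
function is a \emph{template} in the sense of Tsujii and Zhang \cite{TZ}, and
templates were first applied to Fourier decay in \cite{Lec25}. Their roughness is
normally one side of a dichotomy. For H\'enon maps, potential theory excludes the
other side.

Finally, we freeze a well-chosen block of the itinerary. Up to a small error, the
phase $\sum P_j\circ f^{n_j}$ becomes the sum of a function of the past, a function
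of the future, and a term $\Re(xt)$. Here $t$ depends on the future and $x$ is
essentially the template, which depends on the past. The term $\Re(xt)$ forces
cancellation. We prove this by Dolgopyat's method \cite{Dol98}, in the form given
by Dyatlov and Jin \cite{DJ}. The argument applies as soon as one frequency is
exponentially large, and \eqref{e:BD} covers the remaining case.

\section{Measures of large entropy and a Bernoulli tower}\label{s:tower}

We recall some facts from \cite{BLS93,BS91,FS92,FM89,HOV}. In suitable affine
coordinates, $f=h_m\circ\dots\circ h_1$ with $h_k(x,y)=(y,p_k(y)-\delta_kx)$, where
$p_k$ is monic of degree $d_k\ge2$ and $\delta_k\neq0$. The degree of $f$ is
$d=\prod d_k$ and its Jacobian is $\delta=\prod\delta_k$. The Green functions
$G^\pm\ge0$ are plurisubharmonic and locally H\"older continuous, and
$G^\pm\circ f^{\pm1}=dG^\pm$. They vanish exactly on the sets $K^\pm$ of points with
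bounded forward or backward orbit, and are pluriharmonic elsewhere. The sets
$K:=K^+\cap K^-$ and $K^-\cap\{G^+\le C\}$ are compact. We have
$\mu=dd^cG^+\wedge dd^cG^-$, and the entropy of $\mu$ is $\log d$.

On $V^+:=\{|y|>\max(|x|,C)\}$ there is a holomorphic function $\varphi=y+O(1)$ with
$G^+=\log|\varphi|$. The points of $K^-$ where $G^+$ is large lie in $V^+$. From
$\|Dh_k\|\lesssim1+|y|^{d_k-1}$ and a telescoping sum we get, on any bounded set,
\begin{equation}\label{e:Dfn}
\|Df^n\|\le C^ne^{d^nG^+}\qquad(n\ge1).
\end{equation}

An ergodic measure $\nu$ of entropy $h(\nu)>0$ is carried by $K$. By Ruelle's
inequality it has one negative exponent and one positive exponent
$\chi_\nu\ge h(\nu)/2$. Its typical unstable manifolds are injective entire curves
contained in $K^-$.

\begin{lemma}\label{l:record}
For every large integer $A$ there are $C_A>0$ and $h_A<\log d$ such that every
ergodic measure $\nu$ with $h(\nu)>h_A$ satisfies
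\[
\nu\big\{z:\ \|Df^{-k}|_{E^u(z)}\|\le C_A\text{ for all }k\ge0\big\}\ge1-C/\log A,
\]
where $C$ depends only on $f$.
\end{lemma}

\begin{proof}
Let $W:\C\to\C^2$ parametrize a typical unstable manifold. Set $G:=G^+\circ W$,
$\eta:=\Delta G/2\pi$ and $M(t,r):=\max_{\overline\D(t,r)}G$. Let $\gamma_0\le1$ be a
H\"older exponent of $G^+$. If $G(t)=0$ and $\epsilon\le1$, we claim that
\begin{equation}\label{e:M}
M(t,\epsilon r)\lesssim\epsilon^{\gamma_0}M(t,r)\qquad\text{and}\qquad
M(t,r)\lesssim\eta(\D(t,2r))\lesssim M(t,4r).
\end{equation}
We may assume $M(t,r)>0$, the last inequality being Jensen's formula. Take $n\in\Z$
with $1/d<d^nM(t,r)\le1$. Then $f^n\circ W$ maps $\D(t,r)$ into the compact set
$K^-\cap\{G^+\le1\}$, and the Schwarz lemma gives the first estimate. By the Poisson
and Jensen formulas,
\[
M(t,r)\le3\int_0^{2r}\eta(\D(t,s))\frac{ds}s
\le3M(t,2\epsilon r)+3\log(1/\epsilon)\,\eta(\D(t,2r)).
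\]
A small fixed $\epsilon$ gives the middle inequality.

Consider the $A$-adic squares $Q\subset\C$ that meet $\{G=0\}$. If $Q$ has side $r$,
let $w(Q)$ be the maximum of $G$ on the concentric disc of radius $8r$. We ignore
the squares with $w(Q)=0$. Define $n(Q)\in\Z$ by $1/d<d^{n(Q)}w(Q)\le1$. Let
$\Gamma_Q$ be $f^{n(Q)}\circ W$, written in an affine coordinate for which $Q$ is the
unit square centred at $0$. It is uniformly bounded on $\D(0,8)$. For a child $Q'$
of $Q$, set $\varrho(Q'):=w(Q')/w(Q)$. Pick $t_0\in Q$ with $G(t_0)=0$. By
\eqref{e:M} and bounded overlap,
\begin{equation}\label{e:kraft}
\varrho(Q')\lesssim A^{-\gamma_0}\qquad\text{and}\qquad
\sum_{Q'}\varrho(Q')\lesssim\frac{\eta(\D(t_0,2r))}{w(Q)}
\lesssim\frac{M(t_0,4r)}{w(Q)}\le1 .
\end{equation}

Call $Q'$ \emph{critical} if $|\Gamma_Q'|<\epsilon_A$ somewhere on $Q'$. We claim
that, for a suitable $\epsilon_A>0$, the sum of $\varrho$ over the critical children
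is $\lesssim A^{-\gamma_0/2}$. If $M(t_0,4r)\le A^{-\gamma_0/2}w(Q)$, this follows from
\eqref{e:kraft}. Otherwise, the H\"older continuity of $G^+$ shows that some
component of $\Gamma_Q'$ has modulus $\gtrsim A^{-1/2}$ at a point of $\D(0,5)$. By
Jensen's formula, it has $O(\log A)$ zeros in $\D(0,6)$. Such functions form a
compact family of non-zero functions. So there is $\epsilon_A$ such that every
critical child is within distance $1/A$ of one of these zeros. There are then
$O(\log A)$ critical children, and the claim follows from \eqref{e:kraft}.

Call $Q'$ \emph{bad} if it is critical or if $\varrho(Q')<A^{-4}$. Set
$c_1:=\gamma_0/8$. As $Q$ has at most $A^2$ children, the claim and \eqref{e:kraft}
give a constant $C_0$, independent of $A$, such that
\[
\sum_{Q'\text{ not bad}}\varrho(Q')+\sum_{Q'\text{ bad}}\varrho(Q')^{1-c_1}\le C_0 .
\]
Let $Q_0\supset Q_1\supset\cdots$ be the squares containing a point $t$, and set
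\[
q(Q_j):=C_0^{-j}\,\frac{w(Q_j)}{w(Q_0)}\prod_{1\le i\le j,\ Q_i\text{ bad}}
\varrho(Q_i)^{-c_1}.
\]
The sum of $q$ over the descendants of $Q_0$ of generation $j$ is at most $1$. Let
$\nu^u$ be a conditional measure of $\nu$ on our unstable manifold. By the
Borel--Cantelli lemma, for $\nu^u$-almost every $t$ we have
$q(Q_j)\le j^2\nu^u(Q_j)$ for large $j$. Moreover, almost everywhere,
\[
\log\nu^u(Q_j)\le-\Big(\frac{h(\nu)}{\chi_\nu}+o(1)\Big)j\log A
\qquad\text{and}\qquad n(Q_j)\sim\frac{j\log A}{\chi_\nu}.
\]
The first relation follows from the dimension formula of Ledrappier and Young
\cite{LY}. For the second, normalize the parametrization centred at each typical
point by $M(0,1)=1$. Then $f$ acts by a multiplier $\lambda$ with $M(0,1/|\lambda|)=1/d$.
The function $\log|\lambda|$ is bounded by \eqref{e:M} and is cohomologous to
$\log\|Df|_{E^u}\|$. Birkhoff's theorem thus gives
$\log M(t,r)/\log r\to\log d/\chi_\nu$ as $r\to0$, which is what we need.

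Choose $h_A$ such that $(\log d-h(\nu))\log A\le\chi_\nu$ whenever $h(\nu)>h_A$. The
relations above give $\sum_{i\le j,\,Q_i\text{ bad}}\log(1/\varrho(Q_i))\lesssim j$ for
large $j$. We have $0\le n(Q_i)-n(Q_{i-1})\lesssim\log(1/\varrho(Q_i))$, and $\chi_\nu$
is bounded. Hence the intervals $[n(Q_{i-1}),n(Q_i))$ with $Q_i$ bad fill a set of
times of upper density $\lesssim1/\log A$.

If $Q_i$ is not bad, the corresponding interval has length $O(\log A)$ and
$|\Gamma'_{Q_{i-1}}|\ge\epsilon_A$ at $t$. The maps $f^{-k}\circ\Gamma_{Q_{i-1}}$, $k\ge0$,
are uniformly bounded on $\D(0,8)$. By Cauchy's estimates, $f^n(W(t))$ belongs to
the set in the statement for every $n$ in this interval, provided that $C_A$ is
large. We conclude by Birkhoff's theorem.
\end{proof}

\begin{corollary}\label{c:EC}
If $\nu_k$ are ergodic and $h(\nu_k)\to\log d$, then $\nu_k\to\mu$ and
$\chi_{\nu_k}\to\chi_\mu$.
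\end{corollary}

\begin{proof}
Entropy is upper semicontinuous \cite{New} and $\mu$ is the only measure of maximal
entropy, so $\nu_k\to\mu$. Lift $\nu_k$ to $K\times\mathbb P^1$ by means of $E^u$, and
let $\widehat\nu$ be a limit of these lifts. The condition in Lemma~\ref{l:record}
defines a closed subset of $K\times\mathbb P^1$. So $\widehat\nu$ is carried by
directions whose backward iterates are bounded. At a $\mu$-typical point, the only
such direction is $E^u$. Integrating the continuous function
$(z,E)\mapsto\log\|Df(z)|_E\|$ gives the result.
\end{proof}

We use the following results of \cite[Theorems 3.1 and 10.5]{BCS}. Let $X$ be a
Borel homoclinic class of positive entropy of a smooth diffeomorphism of a closed
manifold. Consider the convergent sequences of ergodic measures on $X$ whose
entropy tends to that of $X$. Assume that each limit is hyperbolic of constant
index, with exponents bounded away from $0$ uniformly, and that the sums of the
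positive exponents converge to that of the limit. Then $X$ is strongly positively
recurrent. It is coded by an irreducible countable Markov shift, whose measure of
maximal entropy projects to that of $X$ and has exponential tails for the return
time to any cylinder.

This is the coding of Sarig \cite{Sar} and Ben Ovadia \cite{BO}, and it has the
following properties. It is H\"older continuous. The image of a cylinder lies in a
$(\chi,\epsilon)$-Pesin block, where $\chi>0$ is fixed and $\epsilon$ can be taken
arbitrarily small. Two nearby sequences with the same future (resp.\ past) project
to the same local stable (resp.\ unstable) manifold.

To apply this to $f$ we need a closed manifold. Take balls
$K\Subset\B_1\Subset\B_2$ and extend $f|_{\B_2}$ to a diffeomorphism $g$ of $S^4$.
Let $h$ be a Morse--Smale diffeomorphism of $\R/4\Z$ with sinks $0,2$ and sources
$1,3$. Let $\phi_s$ be a flow supported in $(-1,2)$ that moves points to the right,
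with $\phi_1(-1/2)>3/2$. Choose a smooth function $s:S^4\to[0,1]$ equal to $0$ on
$\B_1$ and to $1$ outside $\B_2$, and consider the map
$(z,\theta)\mapsto(g(z),h\circ\phi_{s(z)}(\theta))$. The regions $\{-1/2<\theta<5/2\}$ and
$\{3/2<\theta<5/2\}$ are trapping, and the points of the first one with
$z\notin\B_2$ are sent into the second. So every chain recurrence class meeting
$K\times\{0\}$ is contained in it. Corollary~\ref{c:EC} therefore gives the above
hypotheses for the homoclinic class of $\mu\times\delta_0$, and the coding takes its
values in $K\times\{0\}$.

\medskip

We induce the Markov shift on a small cylinder, and group a large fixed number of
consecutive returns into one letter. This gives a countable alphabet $\mathcal A$, a
Bernoulli measure $\P$ of full support on $\Omega:=\mathcal A^\Z$ with shift $\sigma$,
a function $\tau:\mathcal A\to\mathbb N^*$ with an exponential moment, and a continuous
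map $\pi:\Omega\to J^*$ such that
\begin{equation}\label{e:tower}
\pi(\sigma\omega)=f^{\tau(\omega_0)}(\pi\omega)\qquad\text{and}\qquad
\langle\mu,g\rangle=\frac1{\E\tau}\int\sum_{0\le\ell<\tau(\omega_0)}
g(f^\ell\pi\omega)\,d\P(\omega).
\end{equation}
The set $\pi(\Omega)$ lies in a fixed Pesin block. We can make its diameter as small
and $\min\tau$ as large as we wish. We write $\omega=(\alpha|\beta)$, with \emph{past}
$\alpha=(\omega_k)_{k<0}$ and \emph{future} $\beta=(\omega_k)_{k\ge0}$. The
\emph{duration} $\tau(w)$ of a word $w$ is the sum of $\tau$ over its letters. We fix
a letter $b$, and write $b^\infty$ for the constant past and for the constant future.

There are affine coordinates $(z_1,z_2)$ in which $\pi(\Omega)\subset\D(0,1/100)^2$,
and the local unstable and stable manifolds of $\pi(\alpha|\beta)$ contain graphs of
small slope over $\{|z_1|<1\}$ and $\{|z_2|<1\}$. These graphs depend only on $\alpha$
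and on $\beta$ respectively. Distances on the stable graphs are multiplied by
$O(e^{-\chi n})$ under $f^n$, and the same holds for the unstable graphs under
$f^{-n}$.

Let $W_\alpha,X_\beta:\C\to\C^2$ be the injective parametrizations of the global
manifolds which extend these graphs, normalized by $z_1\circ W_\alpha(t)=t+O(t^2)$ and
$z_2\circ X_\beta(s)=s+O(s^2)$. By Koebe's theorem they have bounded distortion on
$\D(0,1/5)$. Define
\[
\pi(\omega)=W_\alpha(t(\omega))=X_\beta(s(\omega))\qquad\text{and}\qquad
\Theta(\omega):=\det\big(W_\alpha'(t(\omega)),X_\beta'(s(\omega))\big).
\]
Then $|t|,|s|\le1/50$ and $|\Theta|\asymp1$. Set $\D_0:=\D(0,1/10)$. For a word $w$, the
map $f^{\tau(w)}$ sends $W_\alpha$ to $W_{\alpha w}$ and $X_{w\beta}$ to $X_\beta$. The
changes of parameter are affine, and we denote their slopes by $\lambda^u(\alpha,w)$
and $\lambda^s(w,\beta)$. For suitable $\chi,L>0$, both $|\lambda^u|$ and
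$|\lambda^s|^{-1}$ lie between $e^{\chi\tau(w)}$ and $L^{\tau(w)}$, and they are at
least $10$ for a single letter. We will decrease $\chi$ and increase $L$ finitely
many times. Since the Jacobian is constant,
\begin{equation}\label{e:det}
\lambda^u(\alpha,w)\,\lambda^s(w,\beta)\,\Theta(\alpha w|\beta)
=\delta^{\tau(w)}\,\Theta(\alpha|w\beta).
\end{equation}
In particular, changing $\alpha$ changes $|\lambda^u(\alpha,w)|$ by a bounded factor.

If $f$ is real, it has real coefficients because $J^*$ is Zariski dense in $\C^2$.
We then choose real coordinates $(z_1,z_2)$, and all the quantities above are real.
A function $\Psi$ on $\R^2$ will be extended to $\C^2$ as $\Psi(\Re z)$, so that
$\partial\Psi$ is real on real vectors.

\begin{lemma}\label{l:holder}
If two pasts end with the same word of duration $T$, then the corresponding maps
$W$ differ by $O(e^{-\chi T})$ on $\D_0$. The same holds for futures and the maps
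$X$. Hence, if two sequences agree for a duration $T$ on both sides of the origin,
their values of $t$, $s$ and $\Theta$ differ by $O(e^{-\chi T})$.
\end{lemma}

\begin{proof}
The two graphs are disjoint or equal, and they meet a stable graph at points at
distance $O(e^{-\chi T})$. By Harnack's inequality they are $O(e^{-cT})$-close over
$\{|z_1|\le1/2\}$. It remains to compare the affine parameters. Let
$z\in\pi(\Omega)$ be a point of one of the graphs, and let $\zeta_j$ be $f^{-j}$ followed
by the orthogonal projection onto $E^u(f^{-j}z)$. Since the local unstable manifold
of $f^{-j}z$ has size $\gtrsim e^{-C\epsilon j}$, the function $\zeta_j\circ W$ is univalent
on a disc of radius $\gtrsim e^{cj}$. By Koebe's theorem, after normalization it is
$t+O(e^{-cj})$ on bounded sets. On the other hand, the normalized functions $\zeta_j$
of the two graphs differ by $O(C^je^{-cT})$. Take for $j$ a small multiple of $T$, and
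decrease $\chi$.
\end{proof}

Set $C^u:=\{t(b^\infty|\beta)\}_\beta$ and $C^s:=\{s(\alpha|b^\infty)\}_\alpha$. On a Pesin
box, $\mu$ is the product of the slices of the two Green currents, and these slices
are invariant under holonomy \cite[Section 4]{BLS93}. Together with
\eqref{e:tower}, this gives the following property, and its analogue for pasts.
\begin{itemize}
\item[(P)] If $\mathcal B$ is a compact set of futures with $\P(\mathcal B)>0$, then
$\{t(b^\infty|\beta):\beta\in\mathcal B\}$ has positive measure for
$\Delta(G^+\circ W_{b^\infty})$.
\end{itemize}
Reversing time exchanges the stable and unstable objects. So every statement in
the next section has a mirror image.

\section{Non-linearity of the invariant laminations}\label{s:nonlinear}

We first show that the stable direction agrees with a holomorphic line field only
on a negligible set. The estimates on the escaping set are those of Bedford and
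Smillie \cite{BS98}.

\begin{proposition}\label{p:unique}
Let $\Gamma$ be a holomorphic map from a neighbourhood of a closed disc
$\overline U$ to $\C^2$, and $e$ a nowhere vanishing holomorphic vector field along
$\Gamma$. Set $G:=G^+\circ\Gamma$. If $Z\subset U\cap\{G=0\}$ is compact and
$\sup_n\sup_Z\|Df^ne\|<\infty$, then $\Delta G(Z)=0$.
\end{proposition}

\begin{proof}
Let $y_n$ and $q_n$ be the second coordinates of $f^n\circ\Gamma$ and $Df^ne$. On
$\{G>0\}$ we have, locally uniformly,
\[
\log|y_n|=d^nG+o(1)\qquad\text{and}\qquad\frac{q_n}{d^ny_n}\to q:=2\partial G^+(e),
\]
and $q$ is holomorphic there. Let $U_0$ be the union of the components of
$U\cap\{G>0\}$ on which $q\equiv0$, and $U_1$ the union of the others. The functions
$G_i:=G\mathbf 1_{U_i}$ are continuous and subharmonic.

Consider the subharmonic functions $u_n:=d^{-n}\log\|Df^ne\|$. By \eqref{e:Dfn} and
$\det Df^n=\delta^n$, we have $|u_n|\le G+o(1)$. Off the zeros of $q$, $u_n\to G$ on
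$U_1$. On $U_0$, the vector $Df^ne$ lies in the kernel of $\partial G^+$. At
$f^n\circ\Gamma$ we have $\partial G^+=(2y_n)^{-1}(dy+o(1))$. So, if $e'$ is a vector with
$\partial G^+(e')\ne0$,
\[
\|Df^ne\|\asymp\frac{|\det(Df^ne,Df^ne')|}{|y_n|\,|\partial G^+(Df^ne')|}
\asymp\frac{|\delta|^n}{d^n|y_n|}.
\]
Thus $u_n\to-G$ on $U_0$. By dominated convergence $G_1-G_0$ is subharmonic, and
therefore $\Delta G\le2\Delta G_1$.

The functions $v_n:=n^{-1}(\log|q_n|-d^nG)$ are subharmonic on $U_1$ and upper
semicontinuous on $\overline{U_1}$. They are at most $C$ by \eqref{e:Dfn}, and at most
$O(1/n)$ on $Z$. If $\varpi$ is the harmonic measure of $Z\cap\partial U_1$ in $U_1$,
then $v_n\le C(1-\varpi)+O(1/n)$. Since $v_n\to\log d$ off the zeros of $q$, we get
$\sup\varpi<1$. But the supremum of a harmonic measure is $0$ or $1$, so
$\varpi\equiv0$.

The open set $U_1$ is regular for the Dirichlet problem, because $G_1$ is a barrier
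at its boundary points in $U$. Let $\psi_k$ be continuous on $\overline{U_1}$, harmonic
in $U_1$, and decreasing to $\mathbf 1_Z$ on $\partial U_1$. They decrease to $\varpi=0$ in
$U_1$. Let $\phi\ge0$ be a cut-off function in $U$ equal to $1$ near $Z$. Green's
formula for $\psi_k$ and $\phi\max(G_1-\epsilon,0)$ gives, when $\epsilon\to0$,
\[
\Delta G_1(Z)\le\int\psi_k\phi\,\Delta G_1
=-\int_{U_1}\psi_k\,(2\nabla\phi\cdot\nabla G_1+G_1\Delta\phi).
\]
The last integral tends to $0$ as $k\to\infty$.
\end{proof}

The next lemma is in the spirit of a theorem of Eremenko and van Strien in
dimension one \cite{EvS}. Its first step follows Cantat and Dujardin
\cite[Section 2]{CD}.

\begin{lemma}\label{l:real}
If $C^u$ or $C^s$ is contained in a real line, then $f$ is real.
\end{lemma}

\begin{proof}
We treat $C^u$. Set $W:=W_{b^\infty}$, $G:=G^+\circ W$ and $\eta:=\Delta G/2\pi$. By (P),
the line has a density point for $\eta$ of the form $t(b^\infty|\beta)$, where $\beta$
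contains arbitrarily long runs of $b$. Let $w_k$ be prefixes of $\beta$ ending in the
middle of longer and longer runs. The functions $G^+\circ W_{b^\infty w_k}$ are
rescalings of $G$ around the density point, and they converge to $G$ on $\D_0$. Their
Riesz masses on $\D(t(\sigma^{|w_k|}(b^\infty|\beta)),1/20)$ are bounded, and the part
outside a line tends to $0$. So $\eta$ is carried by a line near
$t(b^\infty|b^\infty)$.

Move the origin to this point, which corresponds to a saddle $p$. If $\lambda$ is its
unstable multiplier, then $G(\lambda t)=d^{\tau(b)}G(t)=:|\lambda|^{\varrho}G(t)$. It follows
that $\lambda$ is real and, after a rotation, that $\eta$ is carried by $\R$. Write
$W=(x,y)$ in the coordinates of the normal form of $f$. Fix $C_0$ such that
$W(t)\in V^+$ when $G(t)>C_0$. Recall that $W$ is bounded on $\{G\le C_0\}$.

Assume first that $G\not\equiv0$ on $\R$. Then $G$ is positive and harmonic in both
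half-planes. So $G/(1+t^2)$ is integrable on $\R$, which forces $\varrho<1$. Therefore
$G(t)=\int\log|1-t/t'|\,d\eta(t')$. This function is invariant under conjugation and
increases to infinity with $|\Im t|$. Hence $O:=\{G>C_0,\ \Im t>0\}$ is connected. On
$O$, the holomorphic functions $\overline{\varphi(W(\bar t))}$ and $\varphi(W(t))$ have the
same modulus, so their ratio is a constant $e^{i\theta}$. As $\varphi=y+O(1)$, the entire
function
\[
\overline{y(\bar t)}-e^{i\theta}y(t)
\]
is bounded on $O$. By symmetry it is bounded on the mirror image of $O$, and it is
bounded on $\{G\le C_0\}$. It is thus constant, and $y(\R)$ lies in a real line.

The same argument applies to $x$. Indeed, $x$ is the second coordinate of the
unstable curve $h_m^{-1}\circ W$ of the H\'enon map $h_m^{-1}fh_m$, whose Green function
along this curve is $G/d_m$. So $W(\R)$ lies in a totally real affine plane. The
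homoclinic points of $p$ belong to $W(\{G=0\})\subset W(\R)$, and they are dense in
$J^*$ \cite{BLS93}. Hence $f$ is real.

It remains to exclude the case where $G=0$ on $\R$. Then $G=c_\pm|\Im t|$ on the two
half-planes, with $c_\pm\ge0$ not both zero. By Liouville's theorem as above,
\[
y=A_+e^{-ic_+t}+A_-e^{ic_-t}+A_0,\qquad\text{with }A_\pm\ne0\text{ if }c_\pm\neq0 .
\]
The functions $x$ and $p_1(y)-\delta_1x$ have the same form, with frequencies
$c_\pm/d_m$ and $d_1c_\pm$. Comparing the expansions, a non-zero $c_\pm/d_m$ belongs to
$\Z c_++\Z c_-$. So $c_+$ and $c_-$ are rationally dependent and $W$ is periodic. This
contradicts the injectivity of $W$.
\end{proof}

\begin{lemma}\label{l:zariski}
No non-zero polynomial on the real vector space $\K$ vanishes on $C^s$ or on $C^u$.
\end{lemma}

\begin{proof}
These sets are infinite by (P), which settles the case $\K=\R$. Let $\K=\C$ and let
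$P$ vanish on $C^s$. The points $s_0=s(b^\infty w|b^\infty)$, where $w$ is a word, are dense
in $C^s$. By Lemma~\ref{l:holder}, as $k\to\infty$,
\[
s(\alpha b^kw|b^\infty)-s_0=\lambda^s(b^kw,b^\infty)
\big(s(\alpha|b^\infty)-s(b^\infty|b^\infty)+o(1)\big).
\]
So $dP(s_0)$ vanishes on a rotated copy of $C^s-s(b^\infty|b^\infty)$, and $dP(s_0)=0$ by
Lemma~\ref{l:real}. Thus the partial derivatives of $P$ vanish on $C^s$. We conclude
by induction on the degree.
\end{proof}

We now define the template. Let $Y_\beta(s)$ be the multiple of
$\partial/\partial z_1$ such that $\det(Y_\beta,X_\beta')=1$. For $\omega=(\alpha|\beta)$, set
\begin{equation}\label{e:template}
e(\omega):=\frac{W_\alpha'(t(\omega))}{\Theta(\omega)}
=Y_\beta(s(\omega))+a(\omega)X_\beta'(s(\omega)).
\end{equation}
This defines a bounded function $a$, with the continuity given by
Lemma~\ref{l:holder}.

Let $l$ be a letter and $\lambda:=\lambda^s(l,\beta)$. Let $s\mapsto\tilde s$ be the
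corresponding affine change of parameter; it maps $\D_0$ into itself. As the
Jacobian is constant,
\[
Df^{\tau(l)}Y_{l\beta}(s)=\delta^{\tau(l)}\lambda^{-1}
\big(Y_\beta(\tilde s)+h(s)X_\beta'(\tilde s)\big),
\]
where $h$ is holomorphic on $\D(0,1/5)$ and $|h|\le L^{\tau(l)}$. Therefore
\[
a(\alpha l|\beta)=h(s(\alpha|l\beta))+\zeta\,a(\alpha|l\beta),\qquad
\zeta:=\lambda^2\delta^{-\tau(l)}.
\]
By \eqref{e:det}, and since $\min\tau$ is large, we can assume
$L^{-\tau(l)}\le|\zeta|\le|\lambda|/2$. Fix $N\ge2$ with $Le^{-N\chi}\le1/2$. For
$H:\D_0\cap\K\to\C$, let $\|H\|_*$ be the Lipschitz constant of the real differential
of order $N-1$ of $H$. Set $H_l(s):=\zeta^{-1}(H(\tilde s)-h(s))$, and write $a-H$ for
the function $a-H\circ s$ on $\Omega$. Then, for some constant $L_1>1$,
\begin{equation}\label{e:transform}
(a-H)(\alpha l|\beta)=\zeta\,(a-H_l)(\alpha|l\beta)\qquad\text{and}\qquad
\|H_l\|_*\le\tfrac12\|H\|_*+L_1^{\tau(l)}.
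\end{equation}

By Lemma~\ref{l:zariski}, there are finitely many points $s_i\in C^s$ on which no
non-zero polynomial of degree less than $N$ vanishes. Taylor's formula gives
\begin{equation}\label{e:interp}
\|H\|_{\Cc^{N-1}}\lesssim\|H\|_*+\max_i|H(s_i')|
\quad\text{for all }s_i'\in\K\text{ close enough to }s_i .
\end{equation}

\begin{lemma}\label{l:rough}
There is no $H$ with $\|H\|_*<\infty$ such that $(a-H)(\alpha|b^\infty)=0$ for all $\alpha$.
\end{lemma}

\begin{proof}
Assume that $H$ exists. Let $\mathcal T$ be the map $H\mapsto H_b$ for the future
$b^\infty$. Solving for the Taylor coefficients of order $\ge N$ at the fixed point of
$s\mapsto\tilde s$, we find a holomorphic function $H^0$ near $\overline{\D_0}$ such that
$\mathcal TH^0-H^0$ is a polynomial of degree less than $N$. Then
$\|\mathcal T^kH-H^0\|_*\to0$, while $\mathcal T^kH=H$ on $C^s$. So $H-H^0$ is a uniform limit
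on $C^s$ of polynomials in $(s,\bar s)$ of degree less than $N$. We can therefore
assume that $H=H^0+P$, where $P$ is such a polynomial.

If $\K=\R$, then $H$ extends holomorphically. If $\K=\C$, we claim that $\dbar P=0$. Fix
a word $w$. Let $H^k$ be obtained by applying to $H$ the transformations
\eqref{e:transform} for the letters of $b^kw$, from right to left. Then $\|H^k\|_*$ is
bounded and $a=H^k$ at all the sequences $(\alpha|b^kwb^\infty)$. By \eqref{e:interp},
$\dbar H^k$ is bounded. Since the functions $h$ are holomorphic and
$|\lambda/\zeta|\ge2$ at each step,
\[
\big|\dbar H^k\big(s(b^\infty|b^kwb^\infty)\big)\big|
\ge2^k\,\big|\dbar P\big(s(b^\infty w|b^\infty)\big)\big| .
\]
Thus $\dbar P$ vanishes on a dense subset of $C^s$, and the claim follows from
Lemma~\ref{l:zariski}.

In both cases, $Y_{b^\infty}+HX_{b^\infty}'$ is a nowhere vanishing holomorphic vector field
along $X_{b^\infty}(\D_0)$. On $C^s$ it spans $E^u$, so its backward iterates are uniformly
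bounded there. Proposition~\ref{p:unique} for $f^{-1}$ now contradicts (P).
\end{proof}

\begin{proposition}\label{p:nonconc}
There is $\gamma_1>0$ such that, for every future $\beta$, every $0<\epsilon<1$ and every
$H$ with $\|H\|_*\le\epsilon^{-\gamma_1}$,
\[
\P\{\alpha:\ |(a-H)(\alpha|\beta)|\le\epsilon\}\lesssim\epsilon^{\gamma_1}.
\]
\end{proposition}

\begin{proof}
We first claim that for every $E$ there are an integer $M$ and a finite set of words
of length $M$ with the following property. If $\beta$ begins with $b^M$ and
$\|H\|_*\le E$, then for one of these words $w$ we have
$|(a-H)(\alpha w|\beta)|\ge1/M$ for all $\alpha$.

Indeed, take a dense sequence of pasts which starts with those defining the points
$s_i$. For each $M$, consider the final words of length $M$ of the first $M$ of them.
If the claim failed for every $M$, the corresponding functions $H$ would be bounded
in $\Cc^{N-1}$ by \eqref{e:interp}. A limit of these functions would contradict
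Lemma~\ref{l:rough}.

Now reveal the letters $\omega_{-1},\omega_{-2},\dots$ one at a time, and let
$\tau_j:=\tau(\omega_{-j})$. Let $H^k$ be the function obtained after $k$ transformations
\eqref{e:transform}. It depends only on $\beta$ and on the first $k$ revealed letters. On
the event in the statement,
\[
|(a-H^k)(\sigma^{-k}\omega)|\le\epsilon L^{\tau_1+\dots+\tau_k}.
\]
Let $n:=\lfloor c_2\log(1/\epsilon)\rfloor$, with $c_2$ small. Outside a set of probability
$O(e^{-cn})$, the right-hand side is at most $\epsilon^{1/2}$ for all $k\le n$. If $\gamma_1$
is small and $n$ is large, then for $n/2\le k\le n$,
\[
\|H^k\|_*\le1+\sum_{j\le k}2^{j-k}L_1^{\tau_j}.
\]
Call $k$ \emph{ready} if $\|H^k\|_*\le E_0:=1+4L_1^{\tau^*}$, where $\tau^*$ is a large
constant. If $k\in[n/2,n]$ is not ready, then $L_1^{\tau_j}>2^{(k-j)/2}L_1^{\tau^*}$ for some
$j\le k$. So the number of such $k$ is $\lesssim\sum_{j\le n}\tau_j\mathbf 1_{\tau_j>\tau^*}$. By
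Chernoff's bound, for $\tau^*$ large, at least $n/4$ times $k\le n$ are ready, outside a
set of probability $O(e^{-cn})$.

Apply the claim with $E:=E_0+2L_1^{\tau(b)}$. At a ready time $k$, there is a conditional
probability at least $q>0$ that the next $2M$ letters are $b^M$ followed by the word
given by the claim for $H^{k+M}$. If this happens and $k+2M\le n$, then
$|(a-H^{k+M})(\sigma^{-k-M}\omega)|\ge1/M>\epsilon^{1/2}$ for $\epsilon$ small. We repeat this
trial at the first ready time after the end of the previous trial. The probability to
be estimated is then $\lesssim e^{-cn}+(1-q)^{n/8M}$, as required.
\end{proof}

Set $r:=N+1$. Below, $\partial\Psi$ is evaluated at $\pi\omega$ and $X'$ stands for
$X'_\beta(s(\omega))$.

\begin{corollary}\label{c:nonconc}
There is $0<\gamma<1$ such that, for every $\Psi:V\to\R$ with $\|\Psi\|_{\Cc^r}\le1$ and
every $0<\epsilon<1$:
\begin{enumerate}
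\item[{\rm(i)}] for every $\beta$ and every $x\in\C$, \
$\P\{\alpha:\ |\partial\Psi(e)-x|\le\epsilon,\ |\partial\Psi(X')|\ge\epsilon^\gamma\}
\lesssim\epsilon^\gamma$;
\item[{\rm(ii)}] $\P\{\omega:\ |\partial\Psi(X')|\le\epsilon,\ |d\Psi|\ge C\epsilon^\gamma\}
\lesssim\epsilon^\gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
We can assume $|x|\lesssim1$. By \eqref{e:template}, $\partial\Psi(e)=F_0(s)+F_1(s)a$, where
$F_0:=\partial\Psi(Y_\beta)$ and $F_1:=\partial\Psi(X_\beta')$ are bounded in $\Cc^N$. Let $H$ be
$(x-F_0)/F_1$ multiplied by a cut-off function of $\epsilon^{-\gamma}F_1$, equal to $1$ where
$|F_1|\ge\epsilon^\gamma$ and to $0$ where $|F_1|\le\epsilon^\gamma/2$. Then
$\|H\|_*\lesssim\epsilon^{-(N+1)\gamma}$, and $|a-H|\le\epsilon^{1-\gamma}$ on the event in (i).
For $\gamma$ small, Proposition~\ref{p:nonconc} gives (i). On the event in (ii), the
derivative $\partial\Psi(W')$ is $\gtrsim C\epsilon^\gamma$ by transversality. So (ii) follows
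from the mirror image of (i) with $x=0$.
\end{proof}

\section{A bilinear oscillatory estimate}\label{s:bilinear}

The next statement says that the Fourier transform of an unstable conditional measure
is small outside a very sparse set of frequencies, even after multiplication by an
arbitrary bounded weight. For self-similar measures, results of this kind go back to
Kaufman \cite{Kau}. The norms in the proof are those of \cite{DJ}.

\begin{proposition}\label{p:bilinear}
For every $\varsigma>0$ there are $\rho,C>0$ with the following property. Let $\alpha$ be a
past, $R\ge1$, and $g$ a measurable function of the future with $|g|\le1$. Let $\eta$ be a
positive measure of mass at most $1$ on $\K\cap\D(0,R)$, giving mass at most
$R^{-\varsigma}$ to every disc of radius $1$. Then
\[
\int\Big|\int g(\beta)\,e^{i\Re(x\,t(\alpha|\beta))}\,d\P(\beta)\Big|^2d\eta(x)\le CR^{-\rho}.
\]
\end{proposition}

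\begin{proof}
There are three futures $\beta_i$ and $c_0>0$ such that
\begin{equation}\label{e:span}
\max_{i,j}\big|\Re\big(y\,(t(\alpha'|\beta_i)-t(\alpha'|\beta_j))\big)\big|\ge c_0|y|
\quad\text{for all pasts }\alpha'\text{ and all }y\in\K .
\end{equation}
Indeed, by Lemma~\ref{l:zariski} this holds for $\alpha'=b^\infty$. It then holds for the
pasts ending with $b^M$, if $M$ is large. Adding the prefix $b^M$ to the $\beta_i$ gives
it for all pasts.

Let $A$ be a large integer and $m$ the least integer with $A^m\ge R$. For $0\le k\le m$,
let $u_k(\beta)$ be the shortest prefix $u$ of $\beta$ with $|\lambda^u(\alpha,u)|\ge A^k$. We
call $u=u_k(\beta)$ a word of level $k$. It is \emph{good} if
$|\lambda^u(\alpha,u)|\le A^{k+1/2}$. Set $t_u:=t(\alpha|ub^\infty)$ and
\[
F_u(x):=\E\big[g(\beta)\,e^{i\Re(x(t(\alpha|\beta)-t_u))}\ \big|\ \beta\text{ begins with }u\big].
\]
The values of $t$ on the cylinder of $u$ form a set of diameter at most $A^{-k}/25$. Let
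$\mathcal D_k$ be the $A$-adic grid of squares of side $A^{k-1}$ (of intervals, if $\K=\R$).
For $I\in\mathcal D_k$, set
\[
N_k(u,I):=\sup_I\max\big(|F_u|,A^k|\nabla F_u|\big).
\]
We have $N_m\le1$.

Fix $u$ of level $k<m$ and $I\in\mathcal D_{k+1}$. Let $v$ run over the words of level $k+1$
extending $u$, with conditional probabilities $p_v$. Set
\[
\xi_v(x):=e^{i\Re(x(t_v-t_u))}F_v(x),\qquad N_v:=N_{k+1}(v,I),\qquad S^2:=\sum p_vN_v^2 .
\]
Then $F_u=\sum p_v\xi_v$. On $I$ we get $A^k|\nabla F_u|\le(1/25+1/A)S\le S/2$ and
\begin{equation}\label{e:variance}
S^2-|F_u|^2=\sum p_v(N_v^2-|\xi_v|^2)+\sum p_v|\xi_v-F_u|^2\ge0 .
\end{equation}

We claim that there is $c_3=c_3(A)>0$ such that, if $u$ is good, the set of $x\in I$ with
$|F_u(x)|^2>(1-c_3)S^2$ has diameter at most $A^{k-1}$. Let $x$ and $x+y$ belong to this
set, with $|y|>A^{k-1}$. Let $v_i$ be the prefix of level $k+1$ of $u\beta_i$. It extends
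$u$ by a number of letters bounded in terms of $A$, so $p_{v_i}\ge q(A)>0$. If $c_3$ is
small, \eqref{e:variance} gives $N_{v_i}\le2S$, and $|\xi_{v_i}-F_u|\le(c_3/q)^{1/2}S$ at both
points. With $\phi_i:=\Re(y(t_{v_i}-t_u))$, the bound on $\nabla F_{v_i}$ gives
\[
|e^{i\phi_i}F_u(x)-F_u(x+y)|\le2(c_3/q)^{1/2}S+2A^{-k-1}|y|S .
\]
We have $|\phi_i-\phi_j|\le1$. Since $u$ is good, \eqref{e:span} provides $i,j$ with
$|\phi_i-\phi_j|\ge(c_0A^{-k-1/2}-2A^{-k-1})|y|$. Subtracting the inequalities for $i$ and
$j$, we obtain for $A$ large
\[
c_0A^{-k-1/2}|y|\lesssim(c_3/q)^{1/2}+A^{-k-1}|y| .
\]
As $|y|>A^{k-1}$, this is impossible if $A$ is large and $c_3$ is then chosen small. The
claim follows.

Thus $N_k(u,I')\le S$ for all the children $I'\in\mathcal D_k$ of $I$. If $u$ is good, then
$N_k(u,I')^2\le(1-c_3)S^2$ except for at most $9$ children, which we call
\emph{exceptional} for $(u,I)$. Let $I_k(x)\in\mathcal D_k$ contain $x$. Iterating, we get
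\[
|F_\varnothing(x)|^2\le\int(1-c_3)^{n(x,\beta)}\,d\P(\beta),
\]
where $n(x,\beta)$ counts the $k<m$ such that $u_k(\beta)$ is good and $I_k(x)$ is not
exceptional for $(u_k(\beta),I_{k+1}(x))$.

Set $\epsilon:=\varsigma/10$. If $u_k$ is not good, its last letter has
$\tau>\tau^*:=\log A/(2\log L)$. Such a letter is the last letter of $u_k$ for
$O(\tau/\log A)$ values of $k$. Moreover, $u_m$ has at most $m\log A$ letters. So the number
of $k<m$ with $u_k$ not good is
\[
\lesssim\frac1{\log A}\sum_{j<m\log A}\tau(\omega_j)\mathbf 1_{\tau(\omega_j)>\tau^*}.
\]
For $A$ large, Chernoff's bound shows that it is at most $\epsilon m$, outside a set of
futures of probability $O(e^{-cm})$.

Fix $\beta$ outside this set. If $n(x,\beta)\le\epsilon m$, then $I_k(x)$ is exceptional for all
but $2\epsilon m$ values of $k$. Hence these $x\in\D(0,R)$ lie in
$O(A^2\,2^m9^mA^{4\epsilon m})$ elements of $\mathcal D_0$. For $A$ large, this number is
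$O_A(R^{5\epsilon})$, so their $\eta$-measure is $O(R^{-\varsigma/2})$. The integral in the
statement is therefore $\lesssim e^{-cm}+R^{-\varsigma/2}+(1-c_3)^{\epsilon m}$.
\end{proof}

\section{Uniform mixing and Fourier decay for H\'enon maps and further remarks}

For a word $w$ and $\Psi$ of class $\Cc^2$, Taylor's formula along $W_\alpha$ and
\eqref{e:det} give
\begin{equation}\label{e:taylor}
\Psi(\pi(\alpha|w\beta))-\Psi(\pi(\alpha|wb^\infty))
=2\Re\Big(c_w\,\partial\Psi\big(e(\alpha|wb^\infty)\big)\,T(\alpha w,\beta)\Big)
+O\big(\|\Psi\|_{\Cc^2}|c_w|^2\big),
\end{equation}
where
\[
c_w:=\lambda^s(w,b^\infty)\,\delta^{-\tau(w)}\qquad\text{and}\qquad
T(\alpha,\beta):=\Theta(\alpha|b^\infty)\big(t(\alpha|\beta)-t(\alpha|b^\infty)\big).
\]
The factor $c_w$ does not depend on $\alpha$, and $|c_w|\asymp|\lambda^u(\alpha,w)|^{-1}$.

Both theorems follow from the next estimate. Note that it puts no upper bound on the
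frequencies $R_j$ or on the gaps.

\begin{proposition}\label{p:main}
Fix $\kappa\ge0$ and $0<\theta\le2^{-\kappa}\chi/20$. There is $\rho>0$ with the following
property. Let $n\ge1$ and let $n_0,\dots,n_\kappa$ be integers with $n_{j+1}-n_j\ge n$. Let
$R_j\ge0$, and let $\psi_j:V\to\R$ satisfy $\|\psi_j\|_{\Cc^r}\le1$. Set
$\varrho_j:=e^{2^j\theta n}$, and say that $j$ is \emph{high} if $R_j\ge\varrho_j$. If some index
is high, then
\[
\Big|\Big\langle\mu,\prod_{j=0}^\kappa e^{iR_j\psi_j\circ f^{n_j}}\Big\rangle\Big|
\lesssim e^{-\rho n}+\sum_{j\text{ high}}\mu\{|d\psi_j|\le e^{-\rho n}\}.
\]
\end{proposition}

\begin{proof}
We can assume that $n$ is large. We say that a quantity is \emph{negligible} if it is
$O(e^{-cn})$.

For $\ell\ge0$, the function $\psi_j\circ f^\ell$ agrees near $J^*$ with a function
$\Psi_{j,\ell}$ on $V$ with $\|\Psi_{j,\ell}\|_{\Cc^r}\le L^{\ell+1}$. To see this, replace $f$ by
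its product with a cut-off function, and increase $L$. We can also assume
$|d\Psi_{j,\ell}|\ge L^{-\ell}|d\psi_j|\circ f^\ell$ on $J^*$. Set
$\epsilon_1:=\min(1/10,\chi/(10\log L))$. Choose $0<\epsilon_2<1/2$ so small that
\[
B:=L^{\epsilon_2n+1}\le e^{\gamma^2\epsilon_1\theta n/8}.
\]

\smallskip
\noindent\emph{Step 1: choice of an observation time.}
By \eqref{e:tower}, we can integrate over the pairs $(\omega,\ell)$ with
$0\le\ell<\tau(\omega_0)$, which carry an invariant probability measure for the suspension of
$\sigma$. Each time $n_i$ falls in some letter $\omega_{k_i}$, at some height $\ell_i$. Let
$\Lambda_k$, $k\in\Z$, be defined by $\Lambda_0=1$ and
$\Lambda_{k+1}/\Lambda_k=|\lambda^u((\omega_i)_{i<k},\omega_k)|$. It is increasing in $k$. The ratio
$\Lambda_k/\Lambda_{k'}$ depends only on the letters of index less than $\max(k,k')$.

For $j$ high, let $\mathcal E_j$ be the following event: $\tau(\omega_{k_i})\le\epsilon_2n$ for all
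high $i$, and $j$ is the least high index that maximizes $R_j\Lambda_{k_j}/\varrho_j$. These
events are disjoint, and the complement of their union has negligible measure. So it
suffices to estimate the integral over one $\mathcal E_j$. By invariance we can assume
$n_j=0$. Then $k_j=0$ and $\ell=\ell_j\le\epsilon_2n$.

\smallskip
\noindent\emph{Step 2: freezing a block.}
Set $R:=\varrho_j^{\epsilon_1}$, so that $B\le R^{\gamma^2/8}$. Let $w=\omega_0\dots\omega_{m-1}$ be the
shortest prefix of the future with $|\lambda^u(b^\infty,w)|\ge R_j/R$, and write
$\omega=(\alpha|w\beta)$. Each letter multiplies $|\lambda^u|$ by at least $10$, and $\tau$ has an
exponential moment. Summing over the possible distances to the threshold before the last
letter, we see that $|\lambda^u(b^\infty,w)|>BR_j/R$ with probability $O(B^{-c})$. We discard
this negligible event. Then
\begin{equation}\label{e:block}
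R/B\lesssim R_j|c_w|\asymp R_j/\Lambda_m\lesssim R\qquad\text{and}\qquad
e^{-\chi\tau(w)}\le R^{-5},
\end{equation}
where we used $L^{\tau(w)}\ge R_j/R\ge\varrho_j^{1/2}$. On $\mathcal E_j$, every high $i$ satisfies
\begin{equation}\label{e:size}
R_i\Lambda_{k_i}/\Lambda_m\lesssim\varrho_iR/\varrho_j .
\end{equation}
Since $R_i\ge\varrho_i$, this forces $k_i<m$. Hence, once $\ell$ and $w$ are fixed, the event
$\mathcal E_j$ depends only on $\alpha$. We now fix $\ell$ and $w$. The past $\alpha$ and the
future $\beta$ are then independent, with their usual laws.

\smallskip
\noindent\emph{Step 3: the other observations.}
Let $\Phi_i(\alpha,\beta)$ be the value of $R_i\psi_i\circ f^{n_i}$. We show that, for $i\ne j$ and
on $\mathcal E_j$, it is the sum of a function of $\alpha$, a function of $\beta$, and a
negligible term.

Let $i<j$, so that $\varrho_i\le\varrho_j^{1/2}$. Changing $\beta$ moves $\pi\omega$ by
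$O(1/\Lambda_m)$ along its unstable graph. If $i$ is not high, backward contraction shows
that $\Phi_i$ changes by $O(\varrho_iR/R_j)$. If $i$ is high, $\pi(\sigma^{k_i}\omega)$ moves by
$O(\Lambda_{k_i}/\Lambda_m)$, and by \eqref{e:size} $\Phi_i$ changes by
$O(B\varrho_iR/\varrho_j)$. Both quantities are $O(R^{-3})$.

Let $i>j$. If $i$ is not high, changing $\alpha$ changes $\Phi_i$ by
$O(\varrho_\kappa e^{-\chi n})$, which is negligible. If $i$ is high, consider
\[
\nabla_i:=\Phi_i(\alpha,\beta)-\Phi_i(\alpha,b^\infty)-\Phi_i(b^\infty,\beta)+\Phi_i(b^\infty,b^\infty)
\]
and set $\lambda:=\Lambda_{k_i}/\Lambda_m$. The word $\omega_0\dots\omega_{k_i-1}$ has duration at
least $n/2$, so $|\nabla_i|\lesssim BR_ie^{-\chi n/2}$. On the other hand, apply
\eqref{e:taylor} to $\Psi_{i,\ell_i}$ and the word $\omega_{k_i}\dots\omega_{m-1}$, for the two
pasts. With Lemma~\ref{l:holder}, this gives
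$|\nabla_i|\lesssim BR_i(\lambda e^{-\chi n/2}+\lambda^2)$. We use the first bound if
$\lambda\ge e^{-\chi n/4}$ and the second otherwise. By \eqref{e:size},
\[
|\nabla_i|\lesssim BR_i\lambda e^{-\chi n/4}\lesssim B\varrho_\kappa e^{-\chi n/4}\le e^{-\chi n/10}.
\]

\smallskip
\noindent\emph{Step 4: the chosen observation.}
Apply \eqref{e:taylor} to $\Psi:=\Psi_{j,\ell}$. By \eqref{e:block}, the remainder
contributes $O(BR^2/R_j)$ to $\Phi_j$. Replacing $T(\alpha w,\beta)$ by $T(b^\infty w,\beta)$ costs
$O(BR\cdot R^{-5})$. Both are negligible. With Step 3, the total phase on $\mathcal E_j$ is,
up to a negligible term,
\[
\Phi^-(\alpha)+\Phi^+(\beta)+\Re\big(x(\alpha)\,t(b^\infty w|\beta)\big),\qquad
x(\alpha):=2R_jc_w\,\Theta(b^\infty w|b^\infty)\,\partial\Psi\big(e(\alpha|wb^\infty)\big),
\]
for some real functions $\Phi^\pm$. We have $x(\alpha)\in\K$ and $|x(\alpha)|<R^2$.

Set $\epsilon:=R^{-1/2}$. Let $\mathcal G$ be the set of $\alpha$ such that
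$|\partial\Psi(X')|\ge B\epsilon^\gamma$ at $(\alpha|wb^\infty)$, and let $\eta$ be the image of
$\P|_{\mathcal G}$ by $x$. By \eqref{e:block}, if $x(\alpha)$ lies in a given disc of radius $1$,
then $\partial\Psi(e)/B$ lies in a given disc of radius $O(1/R)\le\epsilon$. By
Corollary~\ref{c:nonconc}(i) for $\Psi/B$, every disc of radius $1$ has $\eta$-measure
$\lesssim R^{-\gamma/2}$. We apply Proposition~\ref{p:bilinear} with $R^2$ instead of $R$,
$\varsigma=\gamma/5$, the past $b^\infty w$ and $g=e^{i\Phi^+}$. By the Cauchy--Schwarz
inequality, the integral over $\{\alpha\in\mathcal G\}\cap\mathcal E_j$ is negligible, uniformly in
$\ell$ and $w$.

If $\alpha\notin\mathcal G$, then $|\partial\Psi(X')|\le2B\epsilon^\gamma$ at $(\alpha|w\beta)$ for every
$\beta$, by Lemma~\ref{l:holder} and \eqref{e:block}. The function $\Psi$ does not depend on
$w$. So, for each $\ell$, Corollary~\ref{c:nonconc}(ii) shows that outside a set of sequences
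$\omega$ of negligible measure, this can only happen when
\[
|d\psi_j(f^\ell\pi\omega)|\lesssim B^2\epsilon^{\gamma^2}\le R^{-\gamma^2/4}.
\]
Summing over $\ell\le\epsilon_2n$ and using \eqref{e:tower}, we get the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fourier}]
The first assertion is Proposition~\ref{p:main} for $\kappa=0$ and
$n=\lfloor\theta^{-1}\log R\rfloor$. We prove the second one by induction on $D$, together with
the estimate
\begin{equation}\label{e:sublevel}
\mu\{|P|\le\epsilon\}\lesssim\epsilon^{c}\qquad\text{for }\deg P\le D\text{ and }\|P\|=1,
\end{equation}
where $c$ depends on $D$. For $D=0$ there is nothing to prove. Let $\deg P\le D$, and write
$P=P(0)+R\psi$ near $J^*$, with $\|\psi\|_{\Cc^r}\le1$ and $R\asymp\|P-P(0)\|$. Some partial
derivative of $\psi$ agrees near $J^*$ with a polynomial of degree at most $D-1$ and norm
$\asymp1$. So \eqref{e:sublevel} in degree $D-1$ gives
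\begin{equation}\label{e:grad}
\mu\{|d\psi|\le\epsilon\}\lesssim\epsilon^c,
\end{equation}
and the first assertion gives the decay in degree $D$.

Let now $\|P\|=1$. If $\|P-P(0)\|$ is small, then $|P|\ge1/2$ on $J^*$. Otherwise, Esseen's
inequality
\[
\mu\{|P|\le\epsilon\}\lesssim\epsilon\int_{|\xi|\le1/\epsilon}|\langle\mu,e^{i\xi P}\rangle|\,d\xi
\]
and the decay give \eqref{e:sublevel} in degree $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mixing}]
Restrict the $P_j$ to $V$ and write $P_j=P_j(0)+R_j\psi_j$ near $J^*$ as above. Let $n$ be the
smallest gap, which we can assume to be positive. Choose $\theta$ as in
Proposition~\ref{p:main}, with moreover $(\kappa+1)2^{\kappa+1}\theta\le(\log d)/4$.

If some index $j$ is high, then the joint integral is exponentially small by
Proposition~\ref{p:main} and \eqref{e:grad}. So is $\langle\mu,e^{iP_j}\rangle$ by
Theorem~\ref{t:fourier}. If no index is high, then
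$\prod_j\|e^{iR_j\psi_j}\|_{\Cc^2}\lesssim d^{n/4}$, and \eqref{e:BD} bounds the difference by
$O(d^{-n/4})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wiener}]
The first assertion follows by integrating Theorem~\ref{t:mixing} against the measures $m$.
In particular, if $v\in E_D$ has mean zero, then
\[
\|v+v\circ f+\dots+v\circ f^{n-1}\|_{L^2(\mu)}\lesssim\sqrt n\,\|v\|_{E_D}.
\]
Restricting $m$ to bounded sets and taking real parts, we see that smooth functions are dense
in $E_D$. They satisfy the CLT by \cite{BD}. The last inequality shows that both the CLT and
the asymptotic variance pass to the limit.
\end{proof}

\begin{remark}
The class of polynomial phases is stable under polynomial changes of coordinates. By
\cite{FM89}, Theorem~\ref{t:mixing} therefore holds for every polynomial automorphism of $\C^2$
of positive entropy.
\end{remark}

\begin{remark}
When $f$ is real, $\widehat\mu$ is constant in the directions normal to $V$. So the restriction
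to $V$ in Theorem~\ref{t:fourier} is necessary. Likewise, the norm in
Corollary~\ref{c:wiener} cannot be replaced by the uniform norm, which is preserved by
composition with $f$.
\end{remark}

\begin{remark}
The exponents $\vartheta$ and $\rho$ depend on $f$, and they are not explicit because
Proposition~\ref{p:nonconc} relies on a compactness argument. The proof also uses that stable
and unstable manifolds are complex curves. We do not know whether the two theorems hold for all
regular automorphisms of $\C^k$.
\end{remark}

\end{document}
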